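\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\def\CC{\mathbb C}\def\RR{\mathbb R}\def\QQ{\mathbb Q}\def\ZZ{\mathbb Z}
\def\EE{\mathbb E}\def\mm{\mathfrak m}\def\pp{\mathfrak p}
\def\Wscr{\mathcal W}\def\Sscr{\mathcal S}\def\Jscr{\mathcal J}\def\Oscr{\mathcal O}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cl}{Cl}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\St}{St}

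\title{The complex of NCCRs of a threefold singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Nordskova and Van den Bergh, and independently Bousseau, proved that the non-commutative crepant resolutions (NCCRs) of an anticanonical del Pezzo cone are connected by mutations. The modules giving NCCRs are the maximal simplices of a simplicial complex. We prove that this complex is contractible for every complete local Gorenstein threefold singularity which has an NCCR, isolated or not. In the same generality, any two NCCRs are connected by mutations and by exchanges which retain enough summands to span the class group rationally.

For del Pezzo cones we also determine the homotopy type of every link in the complex. It follows that the mutations can be chosen to fix any common summand, and that all relations between mutations come from squares and pentagons. No computer calculations are used.
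\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Main results}
A resolution of a Gorenstein singularity is crepant if it does not change the canonical class. We are concerned with the algebraic counterpart of this notion due to Van den Bergh \cite{VdB}. Let $R$ be a three-dimensional complete local normal Gorenstein $\CC$-algebra with residue field $\CC$. A reflexive $R$-module $M$ is \emph{modifying} if $\End_R(M)$ is Cohen--Macaulay. If in addition $M\neq0$ and $\End_R(M)$ has finite global dimension, then $\End_R(M)$ is a \emph{non-commutative crepant resolution} (NCCR). When such an $M$ is basic we call it an \emph{NCCR module}.

To a non-zero summand $N$ of an NCCR module $M$, Iyama and Wemyss \cite{IW14} associate another NCCR module containing $N$, the \emph{mutation} $\mu_N(M)$. By analogy with flops one would like to know that all NCCRs are connected by mutations. This holds for terminal singularities \cite{IW23}. By \cite[Theorem 1.2]{NV} and \cite[Corollary 1.2]{Bou} it also holds for the completion $\widehat{R_X}$ of the anticanonical ring of a smooth del Pezzo surface $X$.

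Let $\Sigma=\Sigma(R)$ be the simplicial complex whose vertices are the indecomposable modifying modules and whose simplices are the basic modifying modules. If $R$ has an NCCR, then the maximal simplices are the NCCR modules, and they all have the same number $n$ of vertices. Our first two results need no further hypothesis on $R$.

\begin{theorem}[\S\ref{sec:contractible}]\label{thm:contractible}
If $R$ has an NCCR, then $\Sigma(R)$ is contractible.
\end{theorem}

Call a modifying module \emph{spanning} if the classes $(\rk,\det)$ of its summands span $(\ZZ\oplus\Cl(R))\otimes\QQ$. It then has at least $1+\rk\Cl(R)$ distinct indecomposable summands.

\begin{theorem}[\S\ref{sec:spanning}]\label{thm:spanning}
Any two NCCR modules over $R$ are joined by a finite sequence of NCCR modules in which consecutive terms are related by a mutation or have a common spanning summand.
\end{theorem}

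For an isolated terminal singularity $n=1+\rk\Cl(R)$, so only mutations occur. For a del Pezzo cone $n=3+\rk\Cl(R)$, so a step of the second kind changes at most two summands. For general $R$ we do \emph{not} prove that such steps factor into mutations.

That question concerns the links $\Sigma_N$ of the simplices $N$ of $\Sigma$. For del Pezzo cones we determine all of them. Put $d=K_X^2$, so that $n=12-d$. A simplex $N$ is represented by exceptional bundles on $X$ with slopes in a half-open interval of length $d$. Let $p(N)$ be the positive index of inertia of the quadratic form $\chi(v,v)$ on the right orthogonal of these bundles in $K_0(X)_\RR$.

\begin{theorem}[\S\ref{sec:links}]\label{thm:links}
Let $R=\widehat{R_X}$, and let $N\ne0$ be a simplex with $n-k$ vertices, $k\ge1$. One of the following holds.
\begin{enumerate}
\item $p(N)=k$, and $\Sigma_N$ is a finite triangulation of $S^{k-1}$.
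\item $p(N)=k-1$, and $\Sigma_N$ is contractible.
\item $p(N)=k-2$, and $\Sigma_N$ is homotopy equivalent to $S^{k-3}$. In this case $d\le4$ and $k\ge6$.
\end{enumerate}
\end{theorem}

For instance, the link of $R$ is the cluster complex of the stable category of Cohen--Macaulay modules. It is contractible for $d\ge5$ and homotopy equivalent to $S^{8-d}$ for $d\le4$ (Example \ref{ex:R}).

The \emph{exchange graph} $\Gamma_N$ has the NCCR modules containing $N$ as vertices. Its edges are the mutations which replace one indecomposable summand outside $N$.

\begin{theorem}[\S\ref{sec:relations}]\label{thm:relations}
Let $R=\widehat{R_X}$, and let $N$ be a basic modifying module, possibly zero. Then $\Gamma_N$ is connected. Every cycle obtained by alternately mutating two summands has length $4$ or $5$, and filling in these cycles makes $\Gamma_N$ simply connected.
\end{theorem}

The connectedness of $\Gamma_0$ implies \cite[Theorem 1.2]{NV}.

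\subsection{Method of proof}
For reflexive modules $Y,M$ let $e(Y,M)$ be the length of $H^2_\mm(\Hom_R(Y,M))$. Suppose that $Y$ contains an NCCR module, and minimise $e(Y,M)/\rk M$ over \emph{all} non-zero reflexive $M$. The minimum is attained, because after a harmless truncation the generic value of $e(Y,-)$ is a rational polyhedral function on a Grothendieck group. Any sum of minimisers is modifying, since otherwise an extension would do better. So the indecomposable minimisers form a simplex. Letting $Y$ run through convex combinations gives Theorem \ref{thm:contractible}. Prescribing the determinant as well as the rank gives Theorem \ref{thm:spanning}.

For Theorem \ref{thm:links} we decompose the class of a general sheaf on $X$ into exceptional classes and at most one other term. This compares $\Sigma_N$ with a cone cut out by the Euler form, whose shape is governed by a vector rotating in a plane.

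\subsection{Context for this paper}
The closest earlier works are \cite{NV} and \cite{Bou}. Both rest on the classification of certain lattice polygons up to mutation, and both connect helices up to tensoring by line bundles. We use the description of modifying modules by bundles from \cite[\S5]{NV}, but neither of these connectedness proofs. Hara and Hirano \cite{HH} study the chambers attached to the mutations of a modifying module over an isolated singularity, and characterise connectedness by a chain condition on tilting modules.

For cluster algebras from surfaces, Fomin, Shapiro and Thurston \cite{FST} showed that the tagged arc complex is contractible or a homotopy sphere. Qiu and Tang \cite{QT} study cluster complexes by means of flows, and prove the square and pentagon property for Dynkin and Euclidean quivers by an induction on links like the one in \S\ref{sec:relations}. The three cases of Theorem \ref{thm:links} parallel the finite, acyclic and non-acyclic types in Mandel's classification \cite{Man}.

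The polyhedrality we need is Fei's theorem \cite{Fei}, which extends a result of Crawley-Boevey \cite{CB}. Lemma \ref{lem:formula} is the analogue of a standard formula in $2$-Calabi--Yau categories \cite{Pal}. Our treatment of general Harder--Narasimhan filtrations follows Dr\'ezet and Le Potier \cite{DLP}; see \cite{Dr,CH} for the plane and for Hirzebruch surfaces. The sets $\St(E)$ in \S\ref{sec:cones} are modelled on the neighbourhoods of presilting cones in \cite{Asai}.

\section{Notation and Conventions}
The ring $R$ is as in the introduction and is assumed to have an NCCR. Its maximal ideal is $\mm$, and $U=\Spec R\setminus\{\mm\}$. Modules are finitely generated right modules. We write $\hom$ and $\ext^i$ for dimensions over $\CC$.

A simplex of $\Sigma$ is identified with the direct sum of its vertices, and $\Sigma_0=\Sigma$. Two modules are \emph{compatible} if their sum is modifying. A set of vertices is a simplex as soon as its members are pairwise compatible.

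\section{Preliminaries on modifying modules}
\subsection{Mutations}
\begin{theorem}[Iyama--Wemyss {\cite[Theorems 1.22, 1.23, 1.25, 4.16, Corollary 4.18, Proposition 5.11]{IW14}}]\label{thm:IW}\leavevmode
\begin{enumerate}
\item Every simplex of $\Sigma$ lies in a maximal one. The maximal simplices are the NCCR modules, and all have the same number $n$ of vertices.
\item Let $N\neq0$ be a summand of an NCCR module $M$, and let $M'$ be the kernel of a right $\add N$-approximation of $M$. The basic module $\mu_N(M)$ underlying $N\oplus M'$ is an NCCR module.
\item If $R$ is an isolated singularity and $N$ has $n-1$ vertices, then $\mu_N(M)\not\cong M$.
\end{enumerate}
\end{theorem}

\subsection{Extensions on the punctured spectrum}
Fix an NCCR module $T$ and put $\Lambda=\End_R(T)$. The functor $M\mapsto L_M=\Hom_R(T,M)$ identifies reflexive $R$-modules with reflexive $\Lambda$-modules \cite[Lemma 2.5]{IW14}. By the Auslander--Buchsbaum formula, the latter are the $\Lambda$-modules of projective dimension at most one which are projective over $U$. Write $[M]$ for the class of $L_M$ in $K_0(\Lambda)$. A projective resolution of $L_M$ splits locally on $U$, so $\rk M$ and $\det M\in\Cl(R)$ are additive functions of $[M]$.

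For reflexive $M,M'$ put
\[
\EE(M,M')=H^1(U,\mathcal Hom(M,M'))=H^2_\mm(\Hom_R(M,M')),\qquad e(M,M')=\dim\EE(M,M').
\]
Thus $M$ is modifying if and only if $e(M,M)=0$.

\begin{lemma}\label{lem:formula}
We have $e(M,M')=\ext^1_\Lambda(L_M,L_{M'})+\ext^1_\Lambda(L_{M'},L_M)<\infty$.
\end{lemma}
\begin{proof}
The complex $P=\RHom_\Lambda(L_M,L_{M'})$ has $H^0(P)=\Hom_R(M,M')$, its $H^1$ has finite length, and it has no other cohomology. Since $\RHom_R(\Lambda,R)\cong\Lambda$ as bimodules, $\RHom_R(P,R)\cong\RHom_\Lambda(L_{M'},L_M)$. By local duality $H^1_\mm(P)=0$, and $H^2_\mm(P)$ is dual to $\Ext^1_\Lambda(L_{M'},L_M)$. The truncation triangle of $P$ now gives an exact sequence
\[
0\to H^1(P)\to\EE(M,M')\to H^2_\mm(P)\to0.\qedhere
\]
\end{proof}

An element of $\EE(M',M)$ defines a locally split extension on $U$. The sections of its middle term form a reflexive module $M''$, which we call an \emph{extension} of $M$ and $M'$. Rank and determinant are additive on extensions. For every reflexive $Y$ we have an exact sequence
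\[
\Hom_R(Y,M')\xrightarrow{\ \partial\ }\EE(Y,M)\to\EE(Y,M'')\to\EE(Y,M').
\]
Therefore
\begin{equation}\label{eq:subadd}
e(Y,M'')\le e(Y,M)+e(Y,M'),\quad\text{with strict inequality if }\partial\ne0.
\end{equation}

\begin{lemma}\label{lem:strict}
If $e(M,M')>0$, then some element of $\EE(M',M)$ or of $\EE(M,M')$ gives an extension with $e(T,M'')<e(T,M)+e(T,M')$.
\end{lemma}
\begin{proof}
Otherwise $\partial=0$ for $Y=T$ and for all these extensions, so they all come from exact sequences of $\Lambda$-modules. Then both terms in Lemma \ref{lem:formula} are at least $e(M,M')$, which forces $e(M,M')=0$.
\end{proof}

\subsection{General presentations}
For a class $\theta=[P_0]-[P_1]$ with $P_0,P_1$ projective and a module $A$ of finite length, put $\theta(A)=\hom(P_0,A)-\hom(P_1,A)$. Extend this linearly to real $\theta$, and let $f_A(\theta)=\max_{A'\subset A}\theta(A')$. This is a maximum of finitely many integral linear forms.

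\begin{theorem}[Fei {\cite[Theorem 3.6]{Fei}}]\label{thm:Fei}
Let $A$ be a module over a finite-dimensional algebra, and let $\theta=[P_0]-[P_1]$, where $P_0$ and $P_1$ have no common summand. For all sufficiently divisible $a>0$, the cokernel $L$ of a general map $P_1^a\to P_0^a$ satisfies $\hom(L,A)=f_A(a\theta)$.
\end{theorem}

For $j\ge1$ we truncate $e$ as follows:
\[
e_j(Y,M)=\ext^1_\Lambda(L_Y,L_M)+\ext^1_\Lambda(L_M,L_Y/\mm^jL_Y).
\]
We have $\Ext^1_\Lambda(L_M,-)=-\otimes_\Lambda\Ext^1_\Lambda(L_M,\Lambda)$. Hence $e_j(Y,M)\le e(Y,M)$, with equality if $\mm^j$ kills $\Ext^1_\Lambda(L_M,\Lambda)$.

Let $\Theta\subset K_0(\Lambda)_\RR$ consist of the classes which have non-negative multiplicities over $\Lambda_\pp/\operatorname{rad}\Lambda_\pp$ for all $\pp\in U$. If $R_\pp$ is regular, then $\Lambda_\pp$ is a matrix algebra and the condition reads $\rk\ge0$. There are only finitely many other $\pp\in U$. So $\Theta$ is a rational polyhedral cone. It contains every $[M]$.

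\begin{lemma}\label{lem:poly}
Fix $j$. For each reflexive $Y$ there is a function $\varepsilon_Y\ge0$ on $\Theta$, which is a maximum of finitely many integral linear forms, with the following properties.
\begin{enumerate}
\item $e_j(Y,M)\ge\varepsilon_Y([M])$ for all reflexive $M$.
\item Given finitely many $Y$ and a rational $\theta\in\Theta$ of positive rank, there is a reflexive $M$ with $[M]\in\QQ_{>0}\theta$ for which all these inequalities are equalities.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $A$ be the $\CC$-dual of $\Ext^1_\Lambda(L_Y,\Lambda)$ and let $B=L_Y/\mm^jL_Y$. Then
\[
e_j(Y,M)=\hom(L_M,A)+\hom(L_M,B)-[M](B).
\]
Put $\varepsilon_Y(\theta)=f_A(\theta)+f_B(\theta)-\theta(B)$. For $A'\subset A$ we have $\hom(L_M,A)\ge\hom(L_M,A')\ge[M](A')$, and likewise for $B$. This gives (1).

For (2), choose $l\geq1$ such that $\mm^l$ kills all the modules $A,B$ involved. Replace $\theta$ by a sufficiently divisible multiple $[P_0]-[P_1]$ of rank at least two. Choose a finite-dimensional subspace $H\subset\Hom_\Lambda(P_1,P_0)$ which surjects onto the quotient of this module by $\mm^l$. Theorem \ref{thm:Fei} for $\Lambda/\mm^l\Lambda$ gives the required equalities for the cokernel of a general $f\in H$. This cokernel is reflexive if $f$ is locally split injective on $U$, and it remains to check this.

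Let $D\subset U\times H$ be the closed set where the universal map is not locally split injective. Splitting at $\pp$ can be tested modulo the radical of $\Lambda_\pp$, and $H$ generates $\Hom_\Lambda(P_1,P_0)$ over $R$. So the fibre of $D$ over a regular point has codimension at least $\rk\theta+1\ge3$. Over a singular point, which has height two, the fibre has positive codimension because $\theta\in\Theta$. Thus all points of $D$ have height at least three in the polynomial ring $R\otimes\CC[H]$. The prime $\mm\otimes\CC[H]$ has height three and is not in $D$, so it is not in the closure of $D$. Hence some $g\in R\otimes\CC[H]$ vanishes on $D$ and is non-zero modulo $\mm$. For general $f$ the element $g(f)\in R$ is a unit, so $U\times\{f\}$ misses $D$.
\end{proof}

\section{The complex of modifying modules is contractible}
\subsection{Tight modules}
Let $\nu$ be one of the two functions $\rk$ and $(\rk,\det)$, with values in $G=\RR$ or $G=(\ZZ\oplus\Cl(R))\otimes\RR$ respectively. In both cases $G$ is a quotient of $K_0(\Lambda)_\RR$. Let $G^+\subset G$ be the open half-space of positive rank. Every rational point of $G^+$ is a positive multiple of $\nu(M)$ for a sum $M$ of reflexive modules of rank one.

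Fix reflexive modules $Y_1,\dots,Y_m$, with $m\ge0$, and a number $\lambda>0$. For $s\in[0,\lambda]^m$ put
\[
h_s(M)=e(T,M)+\sum_is_i\,e(Y_i,M).
\]
Call a linear form $\varphi$ on $G$ a \emph{lower bound} for $h_s$ if $h_s(M)\ge\varphi(\nu(M))$ for all reflexive $M$. The modules for which equality holds are called \emph{tight}.

\begin{proposition}\label{prop:tight}\leavevmode
\begin{enumerate}
\item For any lower bound, the indecomposable tight modules form a simplex of $\Sigma$, possibly empty.
\item Let $B\subset G^+$ be compact. There is a finite set $\Sscr$ of indecomposable reflexive modules with the following property. For all $s$ and all $w\in B$ there is a lower bound for $h_s$ such that $w$ is a non-negative combination of the $\nu(S)$ with $S\in\Sscr$ tight.
\end{enumerate}
\end{proposition}
\begin{proof}
Sums and summands of tight modules are tight. If $M,M'$ are tight and $e(M,M')>0$, then by \eqref{eq:subadd} the extension from Lemma \ref{lem:strict} violates the lower bound. This proves (1).

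For (2), take an integer $j$, to be fixed shortly. Define $h_{s,j}$ like $h_s$, with $e_j$ in place of $e$. Put $\varepsilon_s=\varepsilon_T+\sum s_i\varepsilon_{Y_i}$ and
\[
\psi(w)=\min\{\varepsilon_s(\theta)\mid\theta\in\Theta,\ \nu(\theta)=w\}\qquad(w\in G^+).
\]
The minimum exists because the problem is polyhedral. The function $\psi$ is non-negative, convex and positively homogeneous. A compact neighbourhood of $B$ lies in the cone spanned by finitely many $\nu(M)$, and $\psi(\nu(M))\le h_s(M)$. So $\psi$ is bounded on this neighbourhood independently of $j$ and $s$. Hence its subgradients $\varphi$ at points of $B$ are also bounded independently of $j$ and $s$. We may therefore fix $j$ so that
\[
j>h_s(T)-\varphi(\nu(T))
\]
for all $s$ and all these subgradients.

Let $\varphi$ be a subgradient at $w\in B$. By homogeneity $\varphi(w)=\psi(w)$ and $\varepsilon_s\ge\varphi\nu$ on $\Theta$. Thus $h_s\ge h_{s,j}\ge\varphi\nu$ on modules, and $\varphi$ is a lower bound.

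We claim that $h_{s,j}(M)=\varphi(\nu(M))$ implies that $M$ is tight. It suffices to show that $\mm^j$ kills $H=\Ext^1_\Lambda(L_M,\Lambda)$. If it does not, then $\mm^{j-1}H\ne\mm^jH$, so some $\xi\in H$ generates a submodule of length at least $j$ in $H/\mm^jH$. Let $0\to\Lambda\to L_{M'}\to L_M\to0$ be the corresponding extension. The long exact sequences give
\[
e_j(T,M')\le e_j(T,M)-j,\qquad e_j(Y_i,M')\le e_j(Y_i,M)+e(Y_i,T).
\]
Hence $h_{s,j}(M')-\varphi(\nu(M'))\le-j+h_s(T)-\varphi(\nu(T))<0$. This contradiction proves the claim.

Subdivide $\Theta$ into a finite fan of pointed rational cones on which $\varepsilon_T$ and all $\varepsilon_{Y_i}$ are linear. For every ray of positive rank choose a module as in Lemma \ref{lem:poly}(2). Let $\Sscr$ consist of the indecomposable summands of these modules. It does not depend on $s$ or $w$.

The set $\Theta_\varphi=\{\varepsilon_s=\varphi\nu\}$ is convex, is a union of cones of the fan, and contains a preimage of $w$. By Lemma \ref{lem:poly}(2) and the claim, its rational points of positive rank are multiples of classes of tight modules. These points are dense in $\Theta_\varphi$. By (1) they lie in a cone spanned by finitely many classes of positive rank. So all rays of the fan in $\Theta_\varphi$ have positive rank. The modules chosen for these rays are tight, and (2) follows.
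\end{proof}

\subsection{Contractibility}\label{sec:contractible}
\begin{proof}[Proof of Theorem \ref{thm:contractible}]
It suffices to show that the inclusion of any finite subcomplex $\Sigma'\subset\Sigma$ is null-homotopic. Let $Y_1,\dots,Y_m$ be its vertices. Let $\Delta\supset|\Sigma'|$ be the full simplex on them, with barycentric coordinates $t_i$. Choose $\lambda>m\cdot\max_ie(T,Y_i)$ and apply Proposition \ref{prop:tight} with $\nu=\rk$ and $B=\{1\}$. For $S\in\Sscr$ and $1\le i\le m$ consider the compact sets
\[
C_S=\{t\in\Delta\mid S\text{ minimises }h_{\lambda t}/\rk\},\qquad D_i=\{t\in|\Sigma'|\mid t_i\ge1/m\}.
\]
Here the minimum is taken over all non-zero reflexive modules. The $C_S$ cover $\Delta$, and the $D_i$ cover $|\Sigma'|$. Discard the empty sets, and label $C_S$ by $S$ and $D_i$ by $Y_i$.

We claim that sets which meet have compatible labels. For two sets $C_S$, possibly equal, this is Proposition \ref{prop:tight}(1). For two sets $D_i$ it is clear. Suppose that $t\in C_S\cap D_i$ and $e(Y_i,S)>0$, and let $S'$ be the extension given by a non-zero element of $\EE(Y_i,S)$. By \eqref{eq:subadd} we have $e(Y_i,S')\le e(Y_i,S)-1$. We also have $e(Y_l,S')\le e(Y_l,S)$ whenever $t_l>0$, since $Y_l$ is then compatible with $Y_i$. So
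\[
h_{\lambda t}(S')\le h_{\lambda t}(S)+e(T,Y_i)-\lambda/m<h_{\lambda t}(S).
\]
As $\rk S'>\rk S$ and $h_{\lambda t}\ge0$, this contradicts $t\in C_S$ and proves the claim.

Enlarge the sets to open ones, in such a way that disjoint sets stay disjoint and $t_i>0$ on the enlargement of $D_i$. Partitions of unity subordinate to the two covers give maps $\rho:\Delta\to|\Sigma|$ and $\beta:|\Sigma'|\to|\Sigma|$. For $t\in|\Sigma'|$ the points $t$ and $\beta(t)$ lie in a common simplex, and so do $\beta(t)$ and $\rho(t)$. Hence the inclusion of $|\Sigma'|$ is homotopic to a map which extends over $\Delta$.
\end{proof}

\subsection{Mutations and spanning summands}\label{sec:spanning}
From now on $\nu=(\rk,\det)$. The \emph{cone} of a simplex is the cone in $G$ spanned by the classes of its vertices. The cone of an NCCR module has non-empty interior.

By a \emph{combination} of class $w$ we mean a finite formal sum $\sum c_SS$ of indecomposable reflexive modules with $c_S\in\RR_{\ge0}$ and $\sum c_S\nu(S)=w$. Extend $h_s$ linearly to combinations. If some combination of class $w$ is supported on modules which are tight for a lower bound $\varphi$, then the minimum of $h_s$ on combinations of class $w$ is $\varphi(w)$. Every minimising combination is then supported on modules which are tight for $\varphi$. So by Proposition \ref{prop:tight} minimising combinations exist for every $w\in G^+$, and they are all supported on one simplex.

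\begin{proof}[Proof of Theorem \ref{thm:spanning}]
Call two NCCR modules equivalent if they are joined by a sequence as in the theorem. Call $w\in G^+$ generic if it lies in no proper rational subspace.

\emph{Step 1. If the cones of $T$ and $T'$ contain the same generic $w$, then $T$ and $T'$ are equivalent.} Apply Proposition \ref{prop:tight} to $h_s=e(T,-)+s\,e(T',-)$, $s\in[0,1]$, and $B=\{w\}$. The combinations of class $w$ supported on $\Sscr$ form a polytope. For each $s$ one of its finitely many vertices minimises $h_s$, and each vertex does so for a closed set of $s$. Since $[0,1]$ is connected, we obtain combinations $c_0,\dots,c_l$ such that $c_0$ minimises $h_0$, $c_l$ minimises $h_1$, and consecutive ones minimise a common $h_s$.

The minimum of $h_0$ is zero, so $c_0$ is supported on $T$. Consecutive supports lie in a common NCCR module, and each support is spanning because $w$ is generic. So $T$ is equivalent to any NCCR module containing the simplex which supports all minimisers of $h_1$. Since $h_1$ is symmetric in $T$ and $T'$, the same holds for $T'$.

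\emph{Step 2. Crossing walls.} By Step 1 and Proposition \ref{prop:tight}, each generic $w$ determines an equivalence class, and every class arises in this way. We show that the class does not depend on $w$.

Apply Proposition \ref{prop:tight} to $h=e(T,-)$ and to a compact convex $B\subset G^+$ with non-empty interior. The hyperplanes spanned by subsets of $\nu(\Sscr)$ cut $B$ into finitely many chambers. Each chamber lies in the cone of a simplex of modules which are tight for some lower bound. So the class is constant on each chamber.

Take two chambers separated by a wall in a hyperplane $H$, and let $\sigma_+,\sigma_-$ be the corresponding simplices. Choose $w_0$ in the wall and in no proper rational subspace of $H$. Let $N\subset\sigma_+$ be the support of a combination of class $w_0$. This combination is minimising, so $N$ is also tight for the lower bound belonging to $\sigma_-$. Hence there are NCCR modules $T_\pm\supset N\cup\sigma_\pm$. The classes of the vertices of $N$ span $G$ or $H$. In the first case $T_+$ and $T_-$ are equivalent by definition.

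In the second case $w_0$ lies in the interior of the cone of $N$ relative to $H$. Choose a vertex $M$ of $\sigma_+$ whose class lies strictly on the side of $H$ containing the first chamber. A right $\add N$-approximation $N'\to M$ is surjective in codimension one, so its kernel has class $\nu(N')-\nu(M)$. Thus $\mu_N(T_+)$ contains $N$ and a vertex strictly on the other side of $H$. The same is true of $T_-$. Both cones therefore contain all points on that side which are close to $w_0$. By Step 1, $\mu_N(T_+)$ is equivalent to $T_-$.
\end{proof}

\begin{corollary}\label{cor:onto}
Let $N\ne0$ be a simplex, and let $G_N$ be the quotient of $G$ by the classes of its vertices. The images of the cones of the simplices of $\Sigma_N$ cover $G_N$.
\end{corollary}
\begin{proof}
Choose $T\supset N$. Apply Proposition \ref{prop:tight} to $h=e(T,-)$ and a neighbourhood $B$ of $\nu(N)$. Finitely many cones of tight simplices cover $B$, and those which contain $\nu(N)$ still cover a neighbourhood of $\nu(N)$. Since $h(N)=0$, the combination $N$ is minimising. It is therefore compatible with each of these simplices. Now project to $G_N$.
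\end{proof}

\section{Sheaves on del Pezzo surfaces}
\subsection{Modifying modules and exceptional bundles}
In the rest of the paper $X$ is a smooth del Pezzo surface of degree $d$ and $R=\widehat{R_X}$. We write $M(1)=M\otimes\omega_X^{-1}$ and fix a smooth anticanonical curve $C$.

For $v\in K_0(X)_\RR$ let $r(v)$ be the rank and put $\deg v=-K_X\cdot c_1(v)$. If $r(v)>0$, put $\mu(v)=\deg v/r(v)$ and $\kappa(v)=\chi(v,v)/r(v)^2$, and let $b(v)$ be the projection of $c_1(v)/r(v)$ to $K_X^\perp$. By the Hodge index theorem, $|b|^2=-b\cdot b$ is positive definite on $K_X^\perp$. With $\tau(t)=t(d-t)/d$, the Riemann--Roch formula gives
\begin{gather}
\frac{2\chi(v,w)}{r(v)r(w)}=\kappa(v)+\kappa(w)-|b(v)-b(w)|^2-\tau(\mu(v)-\mu(w)),\label{eq:RR}\\
\chi(v,w)-\chi(w,v)=r(v)\deg w-r(w)\deg v.\label{eq:skew}
\end{gather}
The next lemma is immediate from \eqref{eq:RR}.

\begin{lemma}\label{lem:hodge}
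Let $v,w$ have positive rank, with $\kappa(v),\kappa(w)\le0$ and $0\le\mu(v)-\mu(w)<d$. Then $\chi(v,w)\le0$, and equality forces $v$ and $w$ to be proportional.
\end{lemma}

Choose an irrational number $x$ and put $I=(x,x+d)$. Let $\Wscr$ be the category of torsion-free sheaves whose Harder--Narasimhan slopes lie in $I$. By Serre duality $\Ext^2$ vanishes on $\Wscr$. Two sheaves in $\Wscr$ are \emph{compatible} if $\Ext^1$ between them vanishes in both directions. Two classes of positive rank with slopes in $I$ are \emph{semiorthogonal} if $\chi(v,w)=0$ when they are ordered so that $\mu(v)\ge\mu(w)$. For equal slopes the order is irrelevant by \eqref{eq:skew}.

We use the following facts from \cite{Gor,KO}, which are recalled in \cite[\S4.2]{NV}. Torsion-free exceptional sheaves are locally free and slope stable, and so they are determined by their classes. Rigid bundles are sums of exceptional bundles. Note also that $\Ext^1(E,E(-1))=0$ for an exceptional bundle $E$. Hence $E|_C$ is simple, and therefore stable.

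\begin{proposition}\label{prop:dictionary}
Sending $E$ to the completion of $\bigoplus_jH^0(E(j))$ identifies the exceptional bundles in $\Wscr$ with the vertices of $\Sigma$, and the two notions of compatibility agree. Distinct compatible vertices are semiorthogonal. The vertices of a maximal simplex form a basis of $K_0(X)$.
\end{proposition}
\begin{proof}
By \cite[\S5.4]{NV} modifying modules are gradable, and they come from bundles $M$ with $\Ext^1(M,M(j))=0$ for all $j$. Conversely, these groups are the graded pieces of $H^2_\mm$ of the endomorphism ring, so their vanishing suffices. Such an $M$ is a sum of exceptional bundles. The grading of an indecomposable module is unique up to shift, and each exceptional bundle has a unique twist in $\Wscr$.

Now let $M\in\Wscr$ be a sum of compatible exceptional bundles. For $j\ge1$, stability on $C$ gives $\Ext^1_C(M|_C,M(j)|_C)=0$. By induction $\Ext^1(M,M(j))=0$ for $j\ge0$, and Serre duality gives the case $j<0$. Semiorthogonality follows from slope stability. The last assertion holds because NCCRs come from full exceptional collections \cite[Theorem 1.1 and its proof]{NV}.
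\end{proof}

In particular $\Cl(R)=\Pic(X)/\ZZ K_X$.

\subsection{Separation and decomposition}
\begin{lemma}\label{lem:separate}
Let $E,E'$ be incompatible vertices. There is a linear form $\ell$ on $K_0(X)_\RR$ with $\ell(E)>0>\ell(E')$, which is non-negative on the sheaves in $\Wscr$ compatible with $E$ and non-positive on those compatible with $E'$.
\end{lemma}
\begin{proof}
We may assume that $\Ext^1(E',E)\ne0$. Let $\mathcal A$ be the heart obtained by tilting $\operatorname{coh}X$ at the slope $x$, so that $\mathcal A$ contains $\Wscr$ and $\Wscr(-1)[1]$. Comparing slopes and using Serre duality, we find that $\Ext^i(M,A)=0$ for $M\in\Wscr$, $A\in\mathcal A$ and $i\ne0,1$.

There is a non-zero map $E\to E'(-1)[1]$. Let $A$ be its image in $\mathcal A$ and put $\ell=\chi(-,A)$. If $\Ext^1(M,E)=0$, then $\Ext^1(M,A)=0$ and $\ell(M)=\hom(M,A)$. If $\Ext^1(E',M)=0$, then $\Hom(M,A)\subset\Hom(M,E'(-1)[1])=0$ and $\ell(M)=-\hom(A,M(-1)[1])$. These two formulas give all the assertions.
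\end{proof}

\begin{proposition}\label{prop:decompose}
Let $N$ be a simplex and let $M\in\Wscr$ be compatible with $N$. Then
\[
[M]=\sum_ia_i[E_i]+\eta,\qquad a_i\ge0,
\]
where the $E_i$ form a simplex containing $N$, and either $\eta=0$ or $2\eta=[F]$ for a bundle $F\in\Wscr$ with $\kappa(F)\le0$ which is compatible with and semiorthogonal to every $E_i$. The slopes of all terms lie between the extreme Harder--Narasimhan slopes of $M\oplus N$.
\end{proposition}
\begin{proof}
\emph{Step 1. The general filtration.} Since $\Ext^2(M,M)=0$, the sheaf $M$ lies in a complete family over a smooth irreducible base. Replace $M$ by a very general member. This preserves compatibility with $N$ and the bounds on the slopes. Then $M'=M\oplus N$ is also a very general member of a complete family. Cut the relative Quot scheme into countably many smooth strata and apply generic smoothness. We find that every subsheaf $A\subset M'$ follows all first order deformations of $M'$. In other words, the map $\Ext^1(M',M')\to\Ext^1(A,M'/A)$ is zero. If $A$ and $M'/A$ lie in $\Wscr$, then this map is surjective, so $\Ext^1(A,M'/A)=0$.

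Order sheaves lexicographically by $(\mu,(\chi+D\cdot c_1)/r)$, where $D\in\Pic(X)_\RR$ is so general that only proportional classes have the same value. This is twisted Gieseker stability \cite{MW}. Let $A_1,\dots,A_l\in\Wscr$ be the Harder--Narasimhan factors of $M'$, in decreasing order. For $i<j$ we have $\chi(A_i,A_j)=-\ext^1(A_i,A_j)\le0$. The previous paragraph gives $\sum_{i\le c<j}\chi(A_i,A_j)=0$ for every $c$. Hence
\[
\RHom(A_i,A_j)=0\qquad(i<j).
\]
If $\kappa(A_i)>0$, then the stable factors of $A_i$ are exceptional and have the same class, so $A_i$ is a power of an exceptional bundle. Let the $E_i$ be the bundles which arise in this way. They include the vertices of $N$, which are summands of $M'$. By Lemma \ref{lem:hodge} at most one factor $A$ has $\kappa(A)\le0$. Let $\eta$ be its class, or zero if there is no such factor.

\emph{Step 2. The bundle $F$.} The stack of sheaves in $\Wscr$ is smooth, so its connected components are irreducible. Let $F$ be a general member of the component containing $A^{\oplus2}$. It is slope semistable, and it inherits from $A$ the vanishing of $\RHom$ to or from each $E_i$.

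For $B\in\Wscr$ we have $H^2(\mathcal End\,B)=\Ext^2(B^{\vee\vee},B^{\vee\vee})=0$. So the deformations of $B$ induce all local deformations of its singularities. Locally $B$ is the cokernel of a matrix, and matrices of this size drop rank in codimension $r(B)+1$. A general deformation of $B$ is therefore locally free along $C$, and it is locally free everywhere if $r(B)\ge2$. In particular $F$ is locally free.

If $B$ is simple and locally free along $C$, then $\Ext^2(B,B(-1))=\CC$. So $\Ext^1(B,B)$ maps onto the trace-free part of $\Ext^1_C(B|_C,B|_C)$. Every bundle on an elliptic curve deforms to a semistable one, so a general deformation of $B$ has semistable restriction to $C$. The component of $F$ contains the direct sum of such deformations of the stable factors of $A^{\oplus2}$. Hence $F|_C$ is semistable.

\emph{Step 3. Compatibility.} Let $B,B'$ be two of the bundles $E_i,F$, ordered so that $\RHom(B,B')=0$ and $\mu(B)\ge\mu(B')$. We must show that $\Ext^1(B',B)=0$. By Serre duality $\RHom(B',B(-1))=0$, so
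\[
\Ext^1(B',B)=\Ext^1_C(B'|_C,B|_C)=\Hom_C(B|_C,B'|_C)^*.
\]
This vanishes if $\mu(B)>\mu(B')$.

If the slopes are equal, then $\hom(B',B)=\ext^1(B',B)$. After dualising if necessary we may assume that $B$ is exceptional. Suppose that $f:B'\to B$ is non-zero. Since $B'$ is rigid or general, $\hom(-,B)$ is constant near $B'$, so $f$ extends to all first order deformations of $B'$. Thus $f_*:\Ext^1(B',B')\to\Ext^1(B',B)$ is zero. On the other hand, $\ker f$ is zero or semistable of the same slope, and $\operatorname{coker}f$ has finite length by the stability of $B$. So $\Ext^2(B',\ker f)=0$ and $\Ext^1(B',\operatorname{coker}f)=0$, which makes $f_*$ surjective. Hence $\ext^1(B',B)=0$, contradicting $f\neq0$.
\end{proof}

\section{Links over del Pezzo cones}\label{sec:links}
In this section we prove Theorem \ref{thm:links}. Fix a simplex $N\ne0$ with $n-k$ vertices, $k\ge1$.

\subsection{The Euler form of a link}
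Let $\widetilde N$ be the set of all twists $E(j)$ of the vertices of $N$. It does not depend on $x$. For $t\in\RR$ consider the $k$-dimensional space
\[
V_t=\{v\in K_0(X)_\RR\mid\chi(E,v)=0\text{ for all }E\in\widetilde N\text{ with }t\le\mu(E)<t+d\}.
\]
By Serre duality, a class of positive rank and slope $t\in I$ is semiorthogonal to all vertices of $N$ if and only if it lies in $V_t$.

The space $V_t$ changes only when $t$ passes a slope $a$ occurring in $\widetilde N$. The members of $\widetilde N$ of slope $a$ are orthonormal for $\chi$, and the map
\begin{equation}\label{eq:transport}
v\mapsto v-\sum_{E\in\widetilde N,\ \mu(E)=a}\chi(v,E)[E]
\end{equation}
is an isometry from $V_a$ to $V_{a+\epsilon}$ for small $\epsilon>0$. We use these maps to identify all the $V_t$ with one space $V$, carrying a bilinear form $\chi_V$. Write $v_t\in V_t$ for the representative of $v\in V$. For $t\le t'\le t+d$, the difference $v_{t'}-v_t$ is a combination of members of $\widetilde N$ with slopes in $[t,t')$. Hence
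\begin{equation}\label{eq:chiV}
\chi_V(v,w)=\chi(v_{t'},w_t)\qquad(t\le t'\le t+d).
\end{equation}
For $t\in[x,x+d]$ the identifications agree with the projections to $K_0(X)_\RR/\langle N\rangle$, where $\langle N\rangle$ is spanned by the vertices of $N$ in $\Wscr$. So we also identify $V$ with this quotient.

Put $\langle v,w\rangle=\chi_V(v,w)-\chi_V(w,v)$ and $V^0=\{v\mid r(v_t)=\deg v_t=0\}$. By \eqref{eq:skew} the maps \eqref{eq:transport} fix such classes, so $V^0$ does not depend on $t$. On $V^0$ we have $\chi_V(v,v)=-c_1(v_t)^2$. This is positive definite, since $V_t$ does not contain the class of a point.

If $V^0$ has codimension less than two, then $\chi_V$ is symmetric. By \eqref{eq:chiV} a maximal simplex of $\Sigma_N$ is then an orthonormal basis, so $p(N)=k$.

Otherwise $V=V^0\oplus Z$ is an orthogonal sum, and $\langle-,-\rangle$ is an area form on the plane $Z$. In particular $p(N)\geq k-2$. Let $z(t)\in Z$ be the vector whose representative in $V_t$ has rank $1$ and degree $t$, and put $q(t)=\chi_V(z(t),z(t))$. Then $q(t)$ is the minimum of $\kappa$ on the classes of slope $t$ in $V_t$, so $q$ has period $d$.

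Let $v,w$ be classes with slopes $t\le t'$ in $I$ which are semiorthogonal to each other and to $N$. By \eqref{eq:chiV},
\begin{equation}\label{eq:pair}
\chi_V(w,v)=0,\qquad\chi_V(v,w)=r(v)r(w)\langle z(t),z(t')\rangle.
\end{equation}

\begin{lemma}\label{lem:rotate}\leavevmode
\begin{enumerate}
\item The path $z$ is continuous, turns strictly counterclockwise, and meets every line through the origin of $Z$.
\item If $t<t'<t+d$ and $q(t)\le0$, then $z(t')$ is not a negative multiple of $z(t)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $0\ne v\in Z$ put $y(t)=\langle z(t),v\rangle=\deg v_t-t\,r(v_t)$. By \eqref{eq:skew}, the coefficient in \eqref{eq:transport} is $\chi(v_a,E)=-r(E)y(a)$. So $y$ is continuous and piecewise affine, and its derivative jumps at $a$ by $-y(a)\sum_{\mu(E)=a}r(E)^2$. Thus $z$ is continuous and piecewise affine, and on each piece $\langle z,z'\rangle=1$. If $y$ had no zero, then $|y|$ would be a positive concave function on $\RR$. It would then be constant, contradicting the jumps. This proves (1).

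If $z(t')=-cz(t)$ with $c>0$, then $q(t')\le0$ and $\chi_V(z(t'),z(t))=-cq(t)\ge0$. This contradicts \eqref{eq:chiV} and Lemma \ref{lem:hodge}.
\end{proof}

By (1), we have $p(N)=k-2$ if and only if $q\le0$ everywhere.

\subsection{From cones to links}\label{sec:cones}
Let $\iota:|\Sigma_N|\to V$ send each vertex to its class and be linear on simplices. Let $Q\subset V$ be the convex cone spanned by the vertices. Call a class \emph{imaginary} if it has positive rank, slope in $I$ and $\kappa\le0$, and is semiorthogonal to $N$. Let $\Jscr\subset V$ consist of $0$ and the images of the imaginary classes.

Apply \eqref{eq:RR} with a fixed vertex of $N$, and use $\kappa\le1$. It follows that the normalised classes $v/r(v)$ of the vertices of $\Sigma_N$ and of the imaginary classes form a bounded set. In particular, only finitely many vertices of $\Sigma_N$ have rank below a given bound.

For a vertex $E$ of $\Sigma_N$, let $D(E)\subset V$ be the closed convex cone spanned by $E$ and by the sheaves in $\Wscr$ which are compatible with $E$ and semiorthogonal to $E$ and $N$. Put $\St(E)=\RR_{>0}[E]+D(E)$. If $E$ is in the support of $s\in|\Sigma_N|$, then $\iota(s)\in\St(E)$. If $E,E'$ are incompatible vertices of $\Sigma_N$, then the form in Lemma \ref{lem:separate} vanishes on $\langle N\rangle$. It is positive on $\St(E)$ and negative on $\St(E')$.

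\begin{lemma}\label{lem:retract}
Let $\Delta\subset V\setminus\Jscr$ be a compact subset of the cone spanned by finitely many vertices. Let $\Sigma'\subset\Sigma_N$ be a finite subcomplex with $\iota|\Sigma'|\subset\Delta$, and let $O_E\supset\St(E)$ be open sets. There is a continuous map $\rho:\Delta\to|\Sigma_N|$ such that
\begin{enumerate}
\item $E$ is in the support of $\rho(\theta)$ only if $\theta\in O_E$;
\item $s$ and $\rho(\iota(s))$ lie in a common simplex for all $s\in|\Sigma'|$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first show that finitely many $\St(E)$ cover $\Delta$. Enumerate the vertices as $E_1,E_2,\dots$ and consider the closed sets $C_j=\bigcup_{i\le j}([E_i]/j+D(E_i))$. Suppose that none of them contains $\Delta$. Passing to a subsequence of the indices $j$, we find $\theta_j\notin C_j$ converging to a point $\theta\in\Delta$. We may take the $\theta_j$ to be combinations of the given finitely many vertices with bounded non-negative rational coefficients.

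Clear denominators and decompose each $\theta_j$ by Proposition \ref{prop:decompose}. There are at most $n+1$ terms, and their slopes stay in a compact subinterval of $I$. After passing to a further subsequence each term converges. Since $\theta_j\notin C_j$, the coefficient of any fixed vertex of $\Sigma_N$ tends to zero. So a term outside $N$ with a non-zero limit is either the term $\eta$ or comes from exceptional bundles whose ranks tend to infinity. In both cases the limit is imaginary. These limits are pairwise semiorthogonal, and hence proportional by Lemma \ref{lem:hodge}. Thus $\theta\in\Jscr$, a contradiction.

Choose a finite set of vertices which contains those of $\Sigma'$ and whose sets $\St(E)$ cover $\Delta$. Using the separating forms, shrink their neighbourhoods $O_E$ so that incompatible vertices have disjoint neighbourhoods. A subordinate partition of unity defines $\rho$.
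\end{proof}

\begin{corollary}\label{cor:inject}
Let $\Omega$ be a relatively open subset of $Q$ which contains $\iota|\Sigma_N|$ and is disjoint from $\Jscr$. Then $\iota:|\Sigma_N|\to\Omega$ is injective on $\pi_m$ for all $m\ge0$.
\end{corollary}
\begin{proof}
Let $g:S^m\to|\Sigma_N|$ be simplicial, and suppose that $\iota g$ extends over a disc in $\Omega$. Triangulate the disc finely and interpolate linearly. Since $Q$ is convex and $\Omega$ is open in $Q$, this gives a piecewise linear extension in $\Omega$. Lemma \ref{lem:retract} applies to its image, and shows that $g\simeq\rho\iota g$ is null-homotopic.
\end{proof}

\subsection{The cases \texorpdfstring{$p(N)=k$ and $p(N)=k-1$}{p(N)=k and p(N)=k-1}}
In these cases we can choose the irrational number $x$ so that
\begin{equation}\label{eq:cut}
\text{every class of rank one and slope $x$ in $V_x$ has $\kappa>0$.}
\end{equation}
Conversely, \eqref{eq:cut} implies $p(N)\ge k-1$. It remains true when $N$ is enlarged.

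\begin{lemma}\label{lem:nappe}
Assume \eqref{eq:cut}. There is a closed pointed convex cone $K\subset V$ which contains $\Jscr$ and is disjoint from $\iota|\Sigma_N|$. It is zero if and only if $p(N)=k$.
\end{lemma}
\begin{proof}
If $p(N)=k$, take $K=0$. Otherwise $\{v\mid\chi_V(v,v)\le0\}=K\cup-K$, where $K$ is a ray or a Lorentz cone. The projection to $Z$ maps $K\setminus0$ to itself.

At $t=x$ and $t=x+d$ the path $z$ is outside $\pm K$. If $z(I)$ met both $K$ and $-K$, it would sweep out both sectors $\pm K\cap Z$ completely, contradicting Lemma \ref{lem:rotate}(2). So we may choose the sign of $K$ such that $z(I)$ misses $-K$. Then $\Jscr\subset K$.

Suppose that $\theta=\sum a_i[E_i]\in\iota|\Sigma_N|$ lies in $K$, with the $E_i$ ordered by slope. Put $w_i=a_ir(E_i)z(\mu(E_i))$. The projection of $\theta$ to $Z$ is $\zeta=\sum w_i\in K\setminus0$. Since $z(I)$ misses the ray through $-\zeta$, the angles from $\zeta$ to the $w_i$ form a non-decreasing sequence in $(-\pi,\pi)$. Divide the $w_i$ into those with angle $\le0$ and those with angle $>0$, and let $w^-$ and $w^+$ be the two sums. Within each group $\langle w_i,w_j\rangle\ge0$ for $i<j$. Moreover $\langle w^-,w^+\rangle=\langle w^-,\zeta\rangle\ge0$. By \eqref{eq:pair},
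\[
\chi_V(\theta,\theta)=\sum_ia_i^2+\sum_{i<j}\langle w_i,w_j\rangle>0.
\]
This contradicts $\theta\in K$.
\end{proof}

An accumulation point of the normalised classes of the vertices has $\kappa=0$. By \eqref{eq:cut} its slope is neither $x$ nor $x+d$. So it is imaginary, and its image lies in $K\setminus0$.

\begin{lemma}\label{lem:full}
Assume \eqref{eq:cut}. Then $Q=V$.
\end{lemma}
\begin{proof}
We use induction on $k$. If $k=1$, then $\Sigma_N$ has two distinct vertices by Theorem \ref{thm:IW}(3). They are incompatible, so they point in opposite directions by Lemma \ref{lem:separate}.

Let $k\ge2$, and suppose that a linear form $\ell_1\ne0$ is non-negative on $Q$. By Lemma \ref{lem:nappe} there is a form $\ell_2$ which is positive on $K\setminus0$ and negative on some vertex. These conditions are open, so we may take $\ell_2$ not proportional to $\ell_1$. By the remark on accumulation points, $\ell_2$ is negative on only finitely many vertices. Hence for a suitable $c\ge0$ the non-zero form $\ell_1+c\ell_2$ is non-negative on all vertices and vanishes on one of them, say $E$. It descends to $V/\RR[E]$, contradicting the induction hypothesis for $N\oplus E$.
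\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:links}(1,2)]
Let $p(N)=k-1$. Then $\Omega=V\setminus K$ is star-shaped about any point of $-K\setminus0$. By Lemmas \ref{lem:nappe} and \ref{lem:full} and Corollary \ref{cor:inject}, all homotopy groups of $\Sigma_N$ vanish.

Let $p(N)=k$. There are no imaginary classes, and hence no accumulation points, so $\Sigma_N$ is finite. Consider the map $|\Sigma_N|\to(V\setminus0)/\RR_{>0}$. If two points have the same image, then their supports are compatible by Lemma \ref{lem:separate}. The points then coincide, since the vertices of a simplex are linearly independent. By Lemma \ref{lem:full} and Proposition \ref{prop:decompose} the image contains all rational rays. It is closed, so the map is a homeomorphism.
\end{proof}

\subsection{The case \texorpdfstring{$p(N)=k-2$}{p(N)=k-2}}
\begin{lemma}\label{lem:six}
If $p(N)=k-2$, then $d\le4$ and $k\ge6$.
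\end{lemma}
\begin{proof}
For a slope $a$ of $\widetilde N$ put $v=\sum r(E)[E]$, summed over the members of $\widetilde N$ of slope $a$. Then $\kappa(v)=1/\sum r(E)^2$. Let $w\in V_t$ represent $z(t)$ for $t=a-d/2$. Since $\chi(v,w)=0$, formula \eqref{eq:RR} gives
\begin{equation}\label{eq:block}
\kappa(v)+q(t)=|b(v)-b(w)|^2+d/4.
\end{equation}
As $q\le0$, we obtain $d\sum r(E)^2\le4$.

If $d=1$, then all ranks are at most two, and the bundles of rank two have odd degree because they are stable on $C$. So $N$ has at most $4+1$ vertices. If $d\ge2$, then $N$ consists of line bundles, whose slopes are integers. This allows at most $4$ vertices for $d=2$ and at most $3$ for $d=3$.

If $d=4$, then each slope $a$ of $\widetilde N$ is taken by a single line bundle $E$, and \eqref{eq:block} forces $q(t)=0$ and $b(w)=b(E)$. Suppose that $E'\in\widetilde N$ has slope $a\pm1$. Formula \eqref{eq:RR} for $E'$ and $w$ gives $|b(E')-b(E)|^2=1/4$, whereas for $E'$ and $E$ it gives $5/4$. So there is no such $E'$, and $N$ has at most two vertices.

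In each case $N$ has at most $6-d$ vertices, and $n=12-d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:links}(3)]
Since $q\le0$, Lemma \ref{lem:rotate} shows that $\langle z(t),z(t')\rangle\ge0$ for $t\le t'$ in $I$. By \eqref{eq:pair},
\[
\St(E)\subset O_E:=\{\theta\mid\chi_V(\theta,E)+\chi_V(E,\theta)>0\},
\]
and $\iota|\Sigma_N|$ lies in $\Omega=\{\theta\in Q\mid\chi_V(\theta,\theta)>0\}$. The set $\Omega$ is disjoint from $\Jscr$.

The form $\chi_V$ is negative semidefinite on $Z$. So the projection $\pi:V\to V/Z$ maps $\Omega$ to $(V/Z)\setminus0$ with convex fibres. The linear forms on $V/Z$ are the $\chi(-,u)$ with $u\in V^0$. By Riemann--Roch these are exactly the forms which vanish on $\langle N\rangle$ and depend only on the rank and on $c_1$ modulo $K_X$. Thus $V/Z=G_N$, and Corollary \ref{cor:onto} gives $\pi(\Omega)=(V/Z)\setminus0$.

The convex cone $Q$ spans $V$ and surjects onto $V/Z$, so its interior also surjects. Moving a point of $\Omega$ slightly towards an interior point of $Q$ in the same fibre, we see that the interior of $\Omega$ meets each fibre over $(V/Z)\setminus0$. Hence $\pi|_\Omega$ has local sections, and by convexity these glue to a global section. Contracting the fibres onto it gives $\Omega\simeq S^{k-3}$.

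By Corollary \ref{cor:inject}, $\iota$ is injective on homotopy groups. In particular $\Sigma_N$ is simply connected, by Lemma \ref{lem:six}. Any map $S^m\to\Omega$ is homotopic to a piecewise linear map $g$. Apply Lemma \ref{lem:retract} to its image and to the sets $O_E$ above. For $\theta$ in this image, $\theta$ and $\iota\rho(\theta)$ have positive square and positive symmetrised product. So the segment between them lies in $\Omega$, and $g\simeq\iota\rho g$. Therefore $\iota$ is also surjective on homotopy groups, and Whitehead's theorem finishes the proof.
\end{proof}

\begin{example}\label{ex:R}
Let $N=R$, represented by $\Oscr_X$, so that $k=11-d$. For $0\le t<d$ formula \eqref{eq:RR} gives $q(-t)=\tau(t)-1$. This has minimum $-1$ and maximum $d/4-1$. Hence the link of $R$ is contractible for $d\ge5$ and homotopy equivalent to $S^{8-d}$ for $d\le4$.
\end{example}

\section{All relations come from squares and pentagons}\label{sec:relations}
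By Theorems \ref{thm:contractible} and \ref{thm:links}, the link of a simplex with $n-k$ vertices is connected for $k\ge2$ and simply connected for $k\ge3$. This includes the empty simplex. For $k=1$ the space $V$ is spanned by an exceptional class, so the link consists of two points. By Theorem \ref{thm:IW}(3), two distinct NCCR modules with $n-1$ common summands are therefore mutations of each other.

\begin{lemma}\label{lem:cycles}
If $k=2$, then $\Gamma_N$ is a line, a square or a pentagon.
\end{lemma}
\begin{proof}
The graph $\Sigma_N$ is connected and all its vertices have valency two, so $\Gamma_N\cong\Sigma_N$ is a line or a cycle. Suppose that it is a cycle. Then $\chi_V$ is positive definite, and the vertices span the rays of a complete fan. In the basis of the lattice $K_0(X)/\langle N\rangle$ given by an edge, the Gram matrix is $\left(\begin{smallmatrix}1&a\\0&1\end{smallmatrix}\right)$ with $|a|\le1$. All vertices are lattice vectors with $\chi_V(v,v)=1$.

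If $a=0$, there are four such vectors, and a complete fan needs all of them. If $|a|=1$, there are six, and they form a regular hexagon. A complete fan using three or six of them admits a rotation taking each vertex to the next, and rotations preserve $\chi_V$. For adjacent vertices $E,E'$ we have $\langle E,E'\rangle\ne0$. So by \eqref{eq:pair} their slopes differ, and $\mu(E)<\mu(E')$ if and only if $\chi_V(E,E')\ne0$. The slopes would then be strictly monotone around the cycle, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:relations}]
The cycles in the statement are the finite graphs $\Gamma_{N'}$, where $N'\supset N$ has $n-2$ vertices. Their lengths are given by Lemma \ref{lem:cycles}. Let $\overline\Gamma_N$ be the $2$-complex obtained by filling them in. We show by induction on $k$ that it is connected and simply connected. For $k\le2$ this has just been seen.

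For $k\ge3$, the subcomplexes $\overline\Gamma_{N\oplus E}$, with $E$ a vertex of $\Sigma_N$, cover $\overline\Gamma_N$. The nerve of this cover is $\Sigma_N$. Every non-empty intersection has the form $\overline\Gamma_{N'}$ with $N'\supsetneq N$, so it is connected and simply connected by induction. By the nerve theorem \cite[Theorem 6]{Bj}, a complex with such a cover has the same $\pi_0$ and $\pi_1$ as its nerve. These are trivial for $\Sigma_N$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Asai} S. Asai, \emph{The wall-chamber structures of the real Grothendieck groups}, Adv. Math. \textbf{381} (2021).
\bibitem{Bj} A. Bj\"orner, \emph{Nerves, fibers and homotopy groups}, J. Combin. Theory Ser. A \textbf{102} (2003), 88--93.
\bibitem{Bou} P. Bousseau, \emph{Geometric helices on del Pezzo surfaces from tilting}, arXiv:2603.22065.
\bibitem{CH} I. Coskun and J. Huizenga, \emph{Existence of semistable sheaves on Hirzebruch surfaces}, arXiv:1907.06739.
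\bibitem{CB} W. Crawley-Boevey, \emph{On homomorphisms from a fixed representation to a general representation of a quiver}, Trans. Amer. Math. Soc. \textbf{348} (1996), 1909--1919.
\bibitem{Dr} J.-M. Dr\'ezet, \emph{Fibr\'es prioritaires g\'en\'eriques instables sur le plan projectif}, arXiv:alg-geom/9709014.
\bibitem{DLP} J.-M. Dr\'ezet and J. Le Potier, \emph{Fibr\'es stables et fibr\'es exceptionnels sur $\mathbb P_2$}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{18} (1985), 193--243.
\bibitem{Fei} J. Fei, \emph{Tropical $F$-polynomials \& general presentations}, J. Lond. Math. Soc. (2) \textbf{107} (2023), 2079--2120.
\bibitem{FST} S. Fomin, M. Shapiro and D. Thurston, \emph{Cluster algebras and triangulated surfaces. Part I: Cluster complexes}, Acta Math. \textbf{201} (2008), 83--146.
\bibitem{Gor} A. L. Gorodentsev, \emph{Exceptional bundles on surfaces with a moving anticanonical class}, Math. USSR-Izv. \textbf{33} (1989), 67--83.
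\bibitem{HH} W. Hara and Y. Hirano, \emph{Stability conditions on noncommutative crepant resolutions of 3-dimensional isolated singularities}, arXiv:2603.04858.
\bibitem{IW14} O. Iyama and M. Wemyss, \emph{Maximal modifications and Auslander--Reiten duality for non-isolated singularities}, Invent. Math. \textbf{197} (2014), 521--586.
\bibitem{IW23} O. Iyama and M. Wemyss, \emph{Tits cone intersections and applications}, preprint.
\bibitem{KO} S. A. Kuleshov and D. O. Orlov, \emph{Exceptional sheaves on del Pezzo surfaces}, Russian Acad. Sci. Izv. Math. \textbf{44} (1995), 479--513.
\bibitem{Man} T. Mandel, \emph{Classification of rank 2 cluster varieties}, SIGMA \textbf{15} (2019), 042.
\bibitem{MW} K. Matsuki and R. Wentworth, \emph{Mumford--Thaddeus principle on the moduli space of vector bundles on an algebraic surface}, Internat. J. Math. \textbf{8} (1997), 97--148.
\bibitem{NV} A. Nordskova and M. Van den Bergh, \emph{NCCRs of cones over del Pezzo surfaces}, arXiv:2604.11319.
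\bibitem{Pal} Y. Palu, \emph{Cluster characters for 2-Calabi--Yau triangulated categories}, Ann. Inst. Fourier \textbf{58} (2008), 2221--2248.
\bibitem{QT} Y. Qiu and L. Tang, \emph{From green mutation to $\mathrm X$-evolution: flows and foliations on cluster complexes}, arXiv:2501.15756.
\bibitem{VdB} M. Van den Bergh, \emph{Non-commutative crepant resolutions}, The legacy of Niels Henrik Abel, Springer, Berlin, 2004, 749--770.
\end{thebibliography}
\end{document}
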